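# The homogeneity problem for isoparametric hypersurfaces in compact symmetric spaces of higher rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which irreducible compact symmetric spaces of higher rank, other than Lie groups, carry inhomogeneous isoparametric hypersurfaces. They form three infinite series and one exceptional space. We also prove that there are no isoparametric families on $E_7$, $E_8$ or their symmetric quotients, and we identify the families on complex quadrics with Osserman curvature tensors.

## 1. Introduction

All symmetric spaces are compact and simply connected, and $\mathrm{Gr}_j(\mathbb R^n)$ denotes the oriented Grassmannian. An *isoparametric family* is a singular Riemannian foliation of codimension one, or equivalently a polar foliation of codimension one. It is *homogeneous* if its leaves are the orbits of a connected group of isometries.

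**Known results.** Polar foliations are classified in rank one. For spheres see the survey [Chi]. Complex and quaternionic projective spaces were treated by Domínguez-Vázquez, Gorodski and Kollross, ending with [DK]. The Cayley plane was settled by Domínguez-Vázquez, Mendes and Radeschi [DMR].

On irreducible spaces of higher rank, nontrivial polar foliations are hyperpolar (Lytchak [Ly], Wiesendorf [Wi]). The irreducible ones of codimension at least two are homogeneous (Christ [Chr]), and the homogeneous ones were classified by Kollross [Ko]. As [DMR] point out, what remains is codimension one in higher rank. Here one has the structure theory of Terng and Thorbergsson [TT], restrictions on multiplicities due to Tang [Ta], and finiteness theorems of Ge, Qian and Tang [GQT]. To my knowledge, the only inhomogeneous examples known on irreducible spaces of higher rank were pull-backs to Lie groups.

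**New results.**

**Theorem A.** *Let $N$ be an irreducible symmetric space of rank at least two which is not a Lie group. Then $N$ has an inhomogeneous isoparametric family if and only if $N$ is one of*
$$\mathrm{Gr}_2(\mathbb R^{4m})\ (m\ge2),\qquad SO(2m)/U(m)\ (m\ge4),\qquad SU(2m)/Sp(m)\ (m\ge3),\qquad E_6/F_4 .$$

On every other such space, Kollross's list is therefore the complete classification.

**Theorem B.** *There is no isoparametric family on $E_7$, on $E_8$, on any of their symmetric quotients, or on $E_6/Sp(4)$. Every family on $F_4$ is, up to inversion, pulled back from the Cayley plane.*

**Theorem C.** *For $n\ge5$, the isoparametric families on $\mathrm{Gr}_2(\mathbb R^n)$ are exactly:*

- *the orbit foliations of $SO(n-1)$;*
- *the foliations by components of level sets of the sectional curvature of an algebraic curvature tensor on $\mathbb R^n$ whose Jacobi operators $R_x|_{x^\perp}$, $|x|=1$, have exactly two eigenvalues, independent of $x$.*

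For $n\neq16$, Nikolayevsky's classification of Osserman tensors [Ni] shows that the latter are the level sets of $\sum_i\langle J_ix,y\rangle^2$, with anticommuting orthogonal complex structures $J_i$.

I do not list all inhomogeneous families on the last three types of space in Theorem A. Nor do I classify the families on the classical groups or on $E_6$, although Section 4 applies to them.

The proof has three parts. Section 3 shows that a family is defined by a matrix coefficient of one irreducible representation. Section 4 determines that representation from the topology of the loop group. The remaining sections identify the matrix coefficient, mostly by degenerating it to Levi subgroups.

## 2. The inhomogeneous examples

By [Wa], if a nonconstant smooth function satisfies
$$|\nabla\phi|^2=c\,\phi(1-\phi),\tag{2.1}$$
then the components of its level sets form an isoparametric family.

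**Lemma 2.1.** *Let $W$ be a real or complex inner product space of functions, with orthonormal basis $\ell_1,\dots,\ell_s$. If $|\ell|^2$ satisfies (2.1) for every unit $\ell\in W$, with the same $c$, then so does $\phi=\sum|\ell_i|^2$.*

*Proof.* Given a point $p$, choose a unit $\ell$ with $|\ell(p)|^2=\phi(p)$. The function $\phi-|\ell|^2$ is nonnegative and vanishes at $p$. So the two gradients agree at $p$. ∎

**The orthogonal series.** Let $J$ be an orthogonal complex structure and let $x,y$ be orthonormal. The function $\ell(g)=\langle Jgx,gy\rangle$ has $|\nabla\ell|^2$ proportional to $1-\ell^2$, so $\ell^2$ satisfies (2.1). It descends both to $\mathrm{Gr}_2$ and to the space of complex structures. With anticommuting $J_1,J_2$, Lemma 2.1 applies to
$$\langle J_1x,y\rangle^2+\langle J_2x,y\rangle^2\ \text{ on }\mathrm{Gr}_2(\mathbb R^{4m}),\qquad \langle Je_1,e_2\rangle^2+\langle Je_1,e_3\rangle^2\ \text{ on }SO(2m)/U(m).$$

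Both spaces are adjoint orbits of a spin group $G$, and $\ell_1,\ell_2$ are the height functions of elements $A_1,A_2\in\mathfrak g$. Suppose a connected subgroup preserves $\phi=(\ell_1+i\ell_2)(\ell_1-i\ell_2)$. By unique factorization in $\mathbb C[G_{\mathbb C}]$, it multiplies $A_1+iA_2$ by phases. Hence it fixes $[A_1,A_2]$, which is a multiple of $J_1J_2$, respectively $e_2\wedge e_3$.

The height function of this commutator is nonconstant on a connected subset of $\phi^{-1}(0)$. In the first case take $\{x\wedge y: y\perp x,J_1x,J_2x\}$ with $x$ fixed. In the second take $\{J:Je_1=e_4\}$. So both families are inhomogeneous.

**The Jordan series.** Let $\mathcal J=\mathrm{Herm}_m(\mathbb H)$ or $\mathrm{Herm}_3(\mathbb O)$. Then $N=SU(2m)/Sp(m)$ or $E_6/F_4$ is the orbit of $1$ in $\mathcal J\otimes\mathbb C$, and $T_1N=i\mathcal J_0$, where $\mathcal J_0$ is the traceless part.

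Let $\ell=\mathrm{tr}((a+ib)\,\cdot)$, where $a+ib$ has rank one and norm one. Adjust the phase so that $\ell(1)=t$ is real. Then $\mathrm{tr}\,b=0$, and $|a|^2-|b|^2=\mathrm{tr}((a+ib)^2)=t^2$. Thus at $1$,
$$|\nabla|\ell|^2|^2=4t^2|b|^2=2t^2(1-t^2).$$
The group permutes these forms, so $|\ell|^2$ satisfies (2.1) everywhere.

Use weight coordinates. For $SU(2m)$ these are the entries $x_{ab}$ of a skew matrix, and every perfect matching is the support of a point of $N$. For $E_6$ the 45 monomials of the cubic form play the role of matchings, and 15 of the 27 coordinates are the $x_{ab}$ of $SU(6)/Sp(3)\subset N$. Lemma 2.1 applies to $W=\langle x_{12},x_{13}\rangle$.

Every other coordinate belongs to a matching that avoids these two. (For $E_6$, each coordinate lies in five otherwise disjoint monomials.) Since $\phi^{-1}(0)$ is torus invariant, $W$ is exactly the space of linear forms vanishing on it.

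A group preserving $\phi$ therefore preserves $W$. It also preserves $W'=\{\ell:\ell\times W=0\}$, where $\times$ is the wedge product or the Freudenthal product. Consider the connected subset $\{x_{14}=1\}$ of $SU(2m)/Sp(m)$, with $m=3$ in the case of $E_6$. There $\phi=0$, while the squared norm of the $W'$-coordinates is the nonconstant function $1+|x_{23}|^2$. So the family is inhomogeneous.

## 3. The defining function

Let $G$ be compact, simple and simply connected. A family on $G/K$ pulls back to $G$, so fix a family on $G$. It has two singular leaves $M_\pm$, of codimensions $m_\pm+1\ge2$, and the other leaves are tubes around each of them. A normal geodesic meets $M_+$ and $M_-$ alternately, at intervals $\pi/\lambda$. These are its focal points, with multiplicities $m_\pm$ [TT, AT].

Put $r=\mathrm{dist}(\cdot,M_+)$ and $f=\cos\lambda r$. Then $f$ is smooth and $|\nabla f|^2=\lambda^2(1-f^2)$.

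**Lemma 3.1.** *For some constant $c$, $\ \Delta f=-\lambda^2\big(1+\frac{m_++m_-}2\big)(f-c)$.*

*Proof.* Along a normal geodesic starting on a regular leaf, the volume density is
$$\det\big(\cos t\sqrt R-R^{-1/2}\sin (t\sqrt R)\,S\big),$$
where $R\ge0$ is the Jacobi operator and $S$ the shape operator. This is an entire function of $t$ of exponential type, polynomially bounded on $\mathbb R$.

A complex zero $t$ gives a nonzero solution of $y''=-t^2Ry$, $y'(0)=-tSy(0)$, $y(1)=0$. Then
$$\textstyle\int|y'|^2=t\langle Sy(0),y(0)\rangle+t^2\int\langle Ry,y\rangle ,$$
which forces $t$ to be real. By Hadamard's factorization theorem, the density is a multiple of $\sin^{m_+}(\lambda r/2)\cos^{m_-}(\lambda r/2)$. The formula follows. ∎

Thus $f$ is a finite sum of matrix coefficients and extends to $G_{\mathbb C}$. We trivialize tangent vectors by left translation and identify weights with vectors in the Lie algebra $\mathfrak t$ of a maximal torus.

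**Lemma 3.2.** *Let $H\ne0$ be dominant, with centralizer $L\subset G_{\mathbb C}$. Let $m$ be the maximum of $\langle\cdot,H\rangle$ on the weights occurring in $f$. For $a,b\in G_{\mathbb C}$ define a function on $L$ by*
$$u(g)=\lim_{s\to\infty}\mathrm e^{-sm}f(a\exp(-isH)\,g\,b).$$
*If a homogeneous invariant polynomial $P$ of degree $2k$ satisfies $P(\nabla f)=p(1-f^2)^k$, then $P(\nabla u)=p(-u^2)^k$.*

*Proof.* The limit exists on all of $G_{\mathbb C}$, together with its derivatives, and satisfies the identity there. It is left invariant under $\exp\mathfrak n^-$, where $\mathfrak n^-$ is the sum of the root spaces negative on $H$. So at points of $L$ its gradient lies in $(\mathfrak n^-)^\perp=\mathfrak l\oplus\mathfrak n^-$. On this space $P$ depends only on the first component. ∎

**Proposition 3.3.** *The function $f-c$ is a matrix coefficient of a single self-dual irreducible representation $V=V_\mu$. We have $|\mu|=\lambda$, every unit normal vector is conjugate to $\mu/\lambda$, and*
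$$m_++m_-=4\langle\rho,\mu\rangle/|\mu|^2,\tag{3.1}$$
*where $\rho$ is half the sum of the positive roots.*

*Proof.* Let $\mu'$ be a dominant vertex of the convex hull of the weights occurring in $f$. For suitable regular $H$ and suitable $a,b$, the limit $u$ is a nonzero multiple of the character $\mu'$. Lemma 3.2 gives $|\mu'|=\lambda$.

Along a normal geodesic $f$ has frequency $\lambda$. Hence $\lambda$ times its direction is conjugate to a vertex $\mu$. The set of unit normal vectors is connected, so $\mu$ does not depend on the geodesic, and $-\mu$ is conjugate to $\mu$.

Now $P(\nabla f)=P(\mu)(1-f^2)^k$ for every invariant $P$ of even degree $2k$. Lemma 3.2 gives $\mu'=\mu$ for every dominant vertex $\mu'$. The other dominant weights in the hull have smaller Casimir eigenvalue, so they are not highest weights of $f-c$. Comparing $|\mu|^2+2\langle\rho,\mu\rangle$ with Lemma 3.1 gives (3.1). ∎

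Identify $X=\mathrm{Ad}(G)\mu$ with the flag variety in $\mathbb P(V)$, and let $x_v$ be a unit vector over $v\in X$. Normalize the invariant bilinear form on $V$ by $|(x_v,x_{-v})|=1$. Write $f(g)=c+\frac12\sum(q_i,gp_i)$ and define the *symbol*
$$\varphi(x,y)=\sum(p_i,x)(q_i,y).$$
It is a holomorphic section of a line bundle on $X\times X$.

Call a nonzero section *real* if its divisor is invariant under the antiholomorphic involution $v\mapsto-v$. Equivalently, it is a multiple of a real vector of the representation. The symbol is real because $f$ is real valued.

**Proposition 3.4.** *Suppose $\varphi=F_1\otimes F_2$. Then the maximum set $Z_i\subset X$ of $|F_i|$ is a submanifold of real dimension $\dim_{\mathbb C}X$. The geodesic $g\exp tv$, $v\in X$, is normal if and only if $-v\in Z_1$ and $\mathrm{Ad}_gv\in Z_2$.*

*At a point of $Z_i$, the $(2,0)$-part $B$ of the Hessian of $\log|F_i|^2$ vanishes on no complex subspace of dimension greater than $\frac12\dim_{\mathbb C} X$.*

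*Proof.* Scale so that $\lambda=1$. The function $p(t)=f(g\exp tv)$ has frequencies in $[-1,1]$. Its coefficient $a$ at $\mathrm e^{it}$ satisfies $2|a|=|\varphi(x_{-v},gx_v)|$. The mean of $(-1)^jp(t+j\pi)$ over $j\in\mathbb Z$ is $2\,\mathrm{Re}(a\mathrm e^{it})$. Hence $|\varphi|\le1$. Equality holds exactly when a segment of length $\pi$ of the geodesic joins $M_+$ to $M_-$, that is, when the geodesic is normal.

The unit normal vectors form a submanifold of $G\times X$ of dimension $\dim G$. It is the preimage of $Z_1\times Z_2$ under the fibre bundle $(g,v)\mapsto(-v,\mathrm{Ad}_gv)$. So the $Z_i$ are submanifolds whose dimensions add up to $2\dim_{\mathbb C}X$.

The Hessian has the form $\mathrm{Re}\,B(y,y)-\|y\|^2$ and vanishes on $TZ_i$. So $TZ_i$ contains no complex line, and it meets trivially every subspace on which $B=0$. The assertions follow. ∎

## 4. The loop group determines $\mu$

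We use the following facts. The ring $A=H_*(\Omega G;\mathbb Z)$ is commutative and torsion free. The ring $H^*(\Omega G;\mathbb Q)$ is polynomial on primitive classes of degrees $2e$, where $e$ runs through the exponents of $G$.

For dominant $\nu$ with $\exp2\pi\nu=1$, the Schubert variety $S_\nu\subset\Omega G$ has real dimension $4\langle\rho,\nu\rangle$. The energy attains its maximum on $S_\nu$ at the conjugates of the loop $\exp 2\pi t\nu$, and these are smooth points [PS, Ch. 8].

By Ginzburg's theorem [Gi, YZ], a primitive class $\sigma$ of degree $2e$ corresponds to an element $z$ of height $e$ in the centralizer of a principal nilpotent element of the Langlands dual Lie algebra. The class $\sigma$ acts on the intersection cohomology of $S_\nu$ as $z$ acts on the irreducible module of highest weight $\nu$.

Let $h=h(\sigma)$ be the dominant conjugate of the neutral element of an $\mathfrak{sl}_2$-triple through $z$. It is a weight of $G$. By $\mathfrak{sl}_2$-theory,
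$$\sigma^{\langle h,\nu\rangle}|_{S_\nu}\neq0,\qquad\text{and}\qquad\langle\sigma^j,[S_\nu]\rangle\ne0\ \Rightarrow\ j\le\langle h,\nu\rangle.\tag{4.1}$$

For $S\subset G$ let $\Pi_S$ be the space of paths from $S$ to $1$, and put $\Pi_\pm=\Pi_{M_\pm}$. The group $\Omega G$ acts on these spaces, so there are orbit maps $\Omega G\to\Pi_S$.

**Theorem 4.1.** *There is an indivisible primitive class $\sigma\in H^{2e}(\Omega G;\mathbb Z)$ with the following properties.*

1. *The image of $H^*(\Pi_\pm;\mathbb Q)$ in $H^*(\Omega G;\mathbb Q)$ is $\mathbb Q[\sigma]$. If the family comes from $G/K$, then $\sigma$ vanishes rationally on $\Omega K$.*
2. *$\mu=d\,h(\sigma)$, where $d=2e/(m_++m_-)$.*
3. *$d\in\{\frac12,1,\frac32,2,3\}$, and $d=3$ only if $e\in\{3,6,12\}$. If $m_\pm$ are odd and not both $1$, then $d=1$ when both normal bundles are orientable, and $d=2$ otherwise.*
4. *For every odd prime $p$, all Steenrod powers $\mathcal P^i$, $i>0$, annihilate $\sigma$ mod $p$.*

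*Proof.* **Step 1: periodicity.** Use coefficients $\mathbb Z[\frac12]$. Let $w_\pm$ be the orientation system of the normal bundle of $M_\pm$. Since $\Pi_G$ is contractible, the Thom isomorphism gives
$$\tilde H_i(\Pi_+)\cong H_{i-m_-}(\Pi_-;w_-).$$

Suppose $w_-$ is nontrivial. As $M_-\simeq G\setminus M_+$, we then have $m_+=1$, and $w_-$ has monodromy $-1$ on the normal circles of $M_+$. So $H_*(\Pi_M;w_-)=0$ for a regular leaf $M$. The Gysin sequence gives $H_i(\Pi_-;w_-)\cong H_{i-m_--1}(\Pi_-)$.

Put $\bar m_\pm=m_\pm$ if $w_\pm$ is trivial, and $\bar m_\pm=2m_\pm+1$ otherwise. We have obtained $A$-linear isomorphisms $\tilde H_i(\Pi_\pm)\cong H_{i-\bar m_\mp}(\Pi_\mp)$. Put $\bar m=\bar m_++\bar m_-$. Then $H_*(\Pi_\pm)$ is free, with Poincaré series
$$(1+t^{\bar m_\mp})/(1-t^{\bar m}).\tag{4.2}$$
Moreover, there are generators $b_l\in H_{l\bar m}(\Pi_+)$ and an $A$-linear shift with $b_{l+1}\mapsto b_l$.

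**Step 2: a Schubert class survives.** This is a variant of the Bott–Samelson cycle construction. Let $\nu$ be a sufficiently divisible positive multiple of $\mu$. By (3.1),
$$D:=\dim S_\nu=(m_++m_-)\lambda|\nu|.$$
We claim that $[S_\nu]b_0\ne0$ over every field of characteristic other than $2$.

Translate so that $1$ is a regular point, at distance $r_0$ from $M_+$. The energy on $\Pi_+$ is then a Morse function. Its critical points have lengths $2\pi j/\lambda+r_0$ and $2\pi j/\lambda-r_0$, with indices $j(m_++m_-)$ and $j(m_++m_-)-m_+$. These indices are all distinct.

Let $\gamma$ be the critical point of index $D$. It is the shortest geodesic followed by a conjugate of $\exp2\pi t\nu$. Prefix the shortest geodesic to every loop of $S_\nu$, dividing the time interval as for $\gamma$. This embeds $S_\nu$ in $\Pi_+$ as a cycle which is smooth at $\gamma$ and on which the energy is maximal at $\gamma$.

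The Hessian is nonpositive on the tangent space of the cycle, which has dimension $D$. So this tangent space projects isomorphically onto the negative space. The cycle therefore has coefficient $\pm1$ on the unique $D$-cell. Since $H_D(\Pi_+)\neq0$ by (4.2), the claim follows. The same holds for $\Pi_-$.

**Step 3: proof of (1) and (3).** Over a field, the kernel of an orbit map in homology is an ideal and a coideal. So its image in cohomology is a Hopf subalgebra.

Grove and Halperin [GH, Theorem 1.8] list the rational homotopy types of $\Pi_M$ for any double disc bundle. In each case $H^*(\Pi_M;\mathbb Q)$ is the tensor product of a finite-dimensional algebra with a polynomial ring $\mathbb Q[u]$. Their list gives the restrictions in (3), with $2e=\deg u$.

The image of this ring in $H^*(\Omega G;\mathbb Q)$ is generated by the image of $u$. It contains the images of $H^*(\Pi_\pm)$, which are nontrivial by Step 2. So all three images equal $\mathbb Q[\sigma]$ with $\sigma$ primitive.

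If $M_+$ contains a coset of $K$, then $\Omega K\to\Pi_+$ factors up to homotopy through the contractible path space of $K$. This completes (1).

**Step 4: proof of (2).** For any dominant $\nu$, the variety $S_\nu$ maps into the paths of energy at most $(r_0+2\pi|\nu|)^2$. This sublevel set has no cohomology above degree $(m_++m_-)(\lambda|\nu|+1)$. Applying (4.1) to large multiples of $\nu$ gives $d\langle h,\nu\rangle\le\lambda|\nu|$. Hence $d|h|\le|\mu|$.

For $\nu$ as in Step 2 we have $\langle\sigma^{D/2e},[S_\nu]\rangle\neq0$. So (4.1) gives $d\langle h,\mu\rangle\ge|\mu|^2$. Equality in Cauchy–Schwarz yields $\mu=dh$.

**Step 5: proof of (4).** Choose $y_1\in A$ with $\langle\sigma,y_1\rangle=1$. By (1), elements of $A$ of degree not divisible by $2e$ annihilate $b_0$, and
$$yb_0=\langle\sigma^j/j!,y\rangle\,y_1^jb_0\qquad(\deg y=2ej).$$
Both $2e$ and $4e$ occur as degrees in (4.2), so $\bar m$ divides $4e$. Write $y_1^2b_0=sb_l$. The shift gives $y_1^{2i}b_0=s^ib_{il}$.

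If $p\mid s$, then $s^i/(2i)!$ has $p$-adic valuation at least $i-\frac{2i-1}{p-1}>0$. This contradicts Step 2. So every $y_1^jb_0$ is a generator at $p$, and the image of $A$ mod $p$ is the polynomial Hopf algebra $\mathbb F_p[y_1]$. Its dual is stable under the Steenrod powers and has primitive elements only in degree $2e$. Since $\mathcal P^i\sigma$ is primitive, it vanishes. ∎

Step 5 also shows that each $\sigma^j/j!$ is $p$-integral, and that for $j=D/2e$ its value on $[S_\nu]$ is a $p$-unit.

**Proposition 4.2.**

*(a) If $G$ is exceptional, then either $h$ is the highest short root (the highest root in type $E$), or $G=E_6$, $e=8$ and $h=\omega_1+\omega_6$.*

*(b) Let $G=SU(n)$, $Spin(n)$ or $Sp(n)$, and put $k=n-e$, $n-1-e$ or $2n+1-e$ respectively. One of the following holds.*

- *$G=Spin(2m)$ and $\mu$ is a multiple of $\omega_1$.*
- *$G=Spin(8)$, $e=3$, and $h$ is $2\omega_3$, $2\omega_4$ or $\omega_1+\omega_3+\omega_4$.*
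- *$\sigma$ is proportional to the double suspension $\sigma_e$ of the Chern class $c_{e+1}$ of the standard representation, and*
$$k\le2,\qquad\text{or}\quad k\le4\text{ and }3\mid e,\qquad\text{or}\quad k\le 2e/5\text{ and }15\mid e.\tag{4.3}$$

*In the last case $e$ is odd unless $G=SU(n)$. If moreover $k\le e$, then $h=\omega_k+\omega_{n-k}$ for $SU(n)$, and $h=\varepsilon_1+\dots+\varepsilon_k$ otherwise.*

*Proof.* (a) We use the known action of $\mathcal P^1$ on the generators $x_{2e+1}$ of $H^*(G;\mathbb F_p)$; see [MNT]. If the Coxeter number minus $e$ is a prime $p\ge5$, then $\mathcal P^1x_{2e+1}$ is indecomposable. At $p=5$ the same holds for $e=4$ in $E_6$ and for $e=9$ in $E_7$.

By Theorem 4.1(4), only the top exponent and $e=8$ in $E_6$ remain. For the top exponent, $z$ is a highest root vector of the dual algebra. For $e=8$, it is a sum of root vectors for the two orthogonal roots of height 8. This gives the stated values of $h$.

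(b) By [BS], $\mathcal P^i\sigma_e=\pm\binom ei\sigma_{e+i(p-1)}$. Taking $i=p^{v_p(e)}$, we see that all powers annihilate $\sigma_e$ only if $k\le(p-1)p^{v_p(e)}$. These inequalities for $p=3$ and $p=5$ imply (4.3). The class $\sigma_e$ corresponds to the $e$-th power of a Jordan block of size $k+e$. For $k\le e$ this power has square zero and rank $k$, which gives $h$.

It remains to consider $G=Spin(2m)$ and $e=m-1$. Let $\chi$ be the class pulled back from $\Omega S^{2m-1}$. Theorem 4.1, applied to the family of parallel hyperspheres, gives $h(\chi)=2\omega_1$. This settles odd $m$.

For even $m\ge6$, write $\sigma=a\sigma_e+b\chi$ over $\mathbb Z[\frac12]$. Condition (4.3) fails, so $p\mid a$ for $p=3$ or $p=5$. Then $(b\chi)^j/j!\equiv\sigma^j/j!$ mod $p$. Hence $\langle\chi^j,[S_\nu]\rangle\ne0$ for $\nu$ as in Step 2 and $j=D/2e$. By (4.1), $2\sum(m-i)\nu_i/(m-1)=j\le2\nu_1$, so $\nu_2=0$.

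For $m=4$, the element $z$ involves two or three of the three mutually orthogonal roots of height 3. This gives the listed values of $h$. ∎

## 5. Restriction to faces

Let $J$ be a proper subset of the simple roots. Let $G_J\subset G_{\mathbb C}$ be the corresponding semisimple subgroup, $V_J\subset V$ the $G_J$-module generated by the highest weight vector, and $X_J\subset X$ its flag variety. The translates $aX_J$, $a\in G_{\mathbb C}$, are the *$J$-faces*. The restriction of a section to such a face, transported to $X_J$, is a *$J$-part* of the section. The set of $J$-parts is $G_J$-invariant.

Let $\pi_J:V\to V_J$ be the projection, and let $\mu_J$ be the component of $\mu$ in the span of $J$. By Lemma 3.2, for all $a,b\in G_{\mathbb C}$,
$$u(g)=\sum(q_i,a\,g\,\pi_Jbp_i)\quad\text{satisfies}\quad\langle\nabla u,\nabla u\rangle=-|\mu_J|^2u^2\ \text{ on }G_J.\tag{5.1}$$
When $u$ is a spherical harmonic, (5.1) says that its homogeneous extension has isotropic gradient.

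**Lemma 5.1.** *Let $u$ be a homogeneous polynomial with isotropic gradient, either quadratic or in at most four variables. Then $u$ is a polynomial in a totally isotropic space of linear forms.*

*Proof.* The linear case is clear. Otherwise let $W$ be the smallest space of linear forms in which $u$ is a polynomial. The Hessian determinant in these variables is nonzero. This is immediate for quadrics, and is the Gordan–Noether theorem [GN] in at most four variables. So the gradient has dense image in $W$. ∎

**Lemma 5.2.** *Let $F$ be a nonzero section of a line bundle on a flag variety.*

*(a) Suppose all $\{\alpha\}$-parts of $F$ are $s$-th powers of linear forms, $s\ge1$. Then exactly one prime factor of $F$ has positive $\alpha$-degree. It has $\alpha$-degree one and multiplicity $s$.*

*(b) Suppose $\alpha,\beta$ are non-adjacent and all $\{\alpha,\beta\}$-parts are products $p(x)q(y)$. Then no prime factor has positive degree in both $\alpha$ and $\beta$.*

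*Proof.* Pull back to the full flag variety, where the faces are the fibres of a projection. A generic fibre meets the reduced divisor in a reduced divisor, which gives (a). The components cut out on it by one prime divisor are permuted transitively by monodromy, so they are homologous. This gives (b). ∎

**Proposition 5.3.** *Suppose $\operatorname{rank}G\ge2$ and $\mu=s\omega$ with $\omega$ fundamental. Then, up to inversion of $G$, $\varphi=\ell^s\otimes F$ for a real vector $\ell\in V_\omega$. In particular $f$ is right invariant under the stabilizer of $\ell$.*

*Proof.* Let $J$ be the node of $\omega$. Then $u$ is a harmonic polynomial on $2\times2$ matrices. Its restriction to the matrices of rank one is the restriction of $\varphi$ to a product of two lines. By Lemma 5.1 this restriction has the form $l^s\otimes p$ or $p\otimes l^s$ with $l$ linear. By irreducibility of $G_{\mathbb C}\times G_{\mathbb C}$, one alternative holds for all $a,b$. Apply Lemma 5.2 on $X\times X$. ∎

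Now suppose the family comes from a symmetric space $G/K$. Then $\varphi=F_K\otimes F$, where $F_K$ spans $V^K$ and $F$ is real. The stabilizer of $F$ preserves every leaf in $G/K$.

Call a proper subset $J$ of the Satake diagram *admissible* if $\mu_J\ne0$, $J$ is stable under the arrows, and no black node outside $J$ is adjacent to $J$. Such a $J$ is the diagram of a symmetric space $N_J$. By the Cartan–Helgason theorem, $\pi_JF_K$ is a nonzero spherical vector for $N_J$.

**Proposition 5.4.** *Let $J$ be admissible. Then no nonzero $J$-part of $F$ is $G_J$-conjugate to a real section. If $N_J$ is a sphere, every $J$-part is the restriction to the null cone of a harmonic polynomial with isotropic gradient.*

*Proof.* Take $b=1$ in (5.1). Then $u$ is the eigenfunction on $N_J$ that corresponds to the $J$-part. This gives the second claim. By (5.1), $u^2$ is also an eigenfunction, with nonzero eigenvalue, so $\int u^2=0$. A real $J$-part would make $u$ a nonzero multiple of a real function, which is impossible. ∎

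**Corollary 5.5.** *Let $\mu=d\sum_{i\in I}\omega_i$.*

*(a) If each node of $I$ is admissible, then $F=\ell^d$ for a real section $\ell$.*

*(b) Suppose the nodes of $I$ are pairwise non-adjacent. Suppose that either each is admissible, or $I$ is an admissible pair joined by an arrow. Then $F=(\prod_{i\in I}\ell_i)^d$, with $\ell_i$ of degree $\omega_i$.*

*Proof.* (a) For a single node, $N_J=S^2$. Apply Proposition 5.4 and Lemmas 5.1 and 5.2(a).

(b) In the first case, each $\{i,i'\}$-part of $\ell$ lies in $\mathbb C^2\otimes\mathbb C^2$. It has rank at most one, since otherwise it is conjugate to a real section. Apply Lemma 5.2(b).

In the second case $N_I=S^3$. The proof of Proposition 5.3 gives one factor $\ell_i^d$, and reality of $F$ gives the other. ∎

## 6. Rank one directions, and the groups $E_n$

Let $\ell\ne0$ be a traceless Hermitian $3\times3$ matrix over $\mathbb A=\mathbb C,\mathbb H$ or $\mathbb O$, with $G=SU(3),Sp(3)$ or $F_4$. The highest weight vectors are the multiples of $a+ib$, where $a$ has eigenvalues $1,0,-1$ and $b$ is a unit off-diagonal entry joining the $\pm1$-eigenspaces. If $\ell$ has distinct eigenvalues, a unique $a$ maximizes $\langle\ell,a\rangle$. The maximum set of $|\ell|$ then has dimension $\dim\mathbb A-1$, whereas $\dim_{\mathbb C}X=4\dim\mathbb A-1$. So Proposition 3.4 gives:

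$(*)$ *If $\varphi=F_1\otimes F_2$ and one $F_i$ is a power of $\ell$, then $\ell$ has a repeated eigenvalue.*

**Proposition 6.1.** *Let $\mu$ be a multiple of $\omega$, where $V_\omega$ is one of the following: the vector representation of $Spin(n)$, $n\geq5$; a spin representation of $Spin(7)$ or $Spin(8)$; the 7-dimensional representation of $G_2$; the traceless Hermitian matrices for $Sp(3)$ or $F_4$.*

*Then up to inversion the family is pulled back from a sphere, $\mathbb HP^2$ or $\mathbb OP^2$. If it comes from a symmetric space $G/K$ of higher rank, it is homogeneous there.*

*Proof.* The first claim follows from Proposition 5.3 and $(*)$. In higher rank $K$ does not fix $\ell$, so $F$ is a power of $\ell$. The stabilizer of $\ell$ acts on $G/K$ with cohomogeneity one [Ko]. The cases are $SO(n-1)$ on $\mathrm{Gr}_j(\mathbb R^n)$, $G_2$ on $\mathrm{Gr}_3(\mathbb R^7)$, $Spin(7)$ on $\mathrm{Gr}_4(\mathbb R^8)$, $SU(3)$ on $G_2/SO(4)$, $Sp(1)Sp(2)$ on $Sp(3)/U(3)$, and $Spin(9)$ on $F_4/Sp(3)Sp(1)$. ∎

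**Proposition 6.2.** *For $G=E_6,E_7,E_8$, the weight $\mu$ is not a multiple of the highest root $\theta$.*

*Proof.* Otherwise we may assume $\varphi=\ell^s\otimes F$ with $\ell\in\mathfrak t$ dominant. Let $K$ be the centralizer of $\ell$.

The highest weight vectors are the multiples of $a+ib$, with $a$ conjugate to $\theta$ and $b$ on a circle in the root plane of $a$. The maximum of $\langle\ell,a\rangle$ is attained exactly on $K\theta$. Let $R$ be the set of roots $\beta$ with $\langle\beta,\theta^\vee\rangle=1$. Then
$$\dim Z_1=1+2\,\#\{\beta\in R:\beta\perp\ell\},\qquad\dim_{\mathbb C}X=1+\#R .$$
These numbers are equal, so exactly one root of each pair $\beta,\theta-\beta$ is orthogonal to $\ell$. Every root orthogonal to $\theta$ is a difference of two elements of $R$. Hence, after scaling, all roots take values in $\{0,\pm1\}$ on $\ell$.

Thus $N=G/K$ is Hermitian symmetric. This excludes $E_8$. For $E_6$ and $E_7$, the space $N$ has dimension 32 and 54 respectively.

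Let $M\subset N$ be a regular leaf. By the proof of Proposition 3.4, the right-trivialized normal vector $w=\mathrm{Ad}_gv$ defines a submersion $M\to Z_2$. Its fibres have dimension $31-21=10$, respectively $53-33=20$.

At a point $p\in M$ we may, after conjugation, take $p=\ell$ and $w$ in the root plane of $\theta$. The centralizer $C$ of $\mathfrak{su}(2)_\theta$ is $SU(6)$, respectively $Spin(12)$. It fixes $w$, so the orbit $Y=Cp$ lies in the fibre.

The roots in $R$ span the $C$-module $U=\Lambda^3\mathbb C^6$, respectively a half-spin module. The element $p-\theta^\vee/2$ has weights $\pm\frac12$ on $U$. So $Y$ is $\mathbb CP^5$, respectively the complex quadric $Q^{10}$. By dimension, $Y$ is a component of the fibre. Its real normal bundle in $N$ is therefore trivial.

On the other hand, this normal bundle is the sum of a trivial bundle and the $\frac12$-eigenbundle in $U$. Let $L$ be the tautological line bundle of $\mathbb CP^5$. For $E_6$ the eigenbundle is, up to conjugation, $E=L\otimes\Lambda^2L^\perp$.

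For $E_7$, restrict to a $\mathbb CP^5\subset Q^{10}$ for which $U=\Lambda^1\oplus\Lambda^3\oplus\Lambda^5$ under $SU(6)$. The eigenbundle becomes $E\oplus L\oplus(L^\perp)^*$, and the sum of the last two terms is trivial as a real bundle. In both cases, then, $E$ is stably trivial as a real bundle.

In complex $K$-theory, $E=15L-6L^2+L^3$. Let $x$ be the realification of $L$. The realification of $E$ is
$$15x-6(x^2-2)+(x^3-3x)=(x-2)^3+20.$$
But $KO(\mathbb CP^5)=\mathbb Z[y]/(2y^3,y^4)$ with $y=x-2$ [Sa]. So $y^3\ne0$, a contradiction. ∎

## 7. The cases decided by faces

From now on $N=G/K$ has rank at least two. In each surviving case we find a group that fixes $F$ and acts on $N$ with cohomogeneity one by [Ko]. The family is then homogeneous.

**Lemma 7.1.** *Let $k\ge2$.*

*(a) Let $\ell\neq0$ be a real $k$-form on $\mathbb R^n$, $n\ge2k+4$. For isotropic $I\subset\mathbb C^n$ of dimension $k-i$, let $\ell_I$ be the induced $i$-form on $I^\perp/I$. Suppose that for $i\in\{1,2\}$ with $i<k$, no nonzero $\ell_I$ is conjugate to a multiple of a real form. Then $k=2$ and $\ell$ is a multiple of an orthogonal complex structure.*

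*(b) Let $\psi\ne0$ be a $k$-form on $\mathbb C^n$, $n\ge2k+2$, and let $\bar\psi$ be the conjugate form on the dual space. For $I\subset I'$ of dimensions $k-i$ and $n-k+i$, let $\psi_I,\bar\psi_I$ be the induced $i$-forms on $I'/I$ and its dual. Suppose that for $i\in\{1,2\}$ with $i<k$, no nonzero product $\psi_I\bar\psi_I$ is conjugate to a real section. Then $k=2$ and $\psi$ is a multiple of a unitary symplectic form.*

*Proof.* (a) We show by induction on $i$ that $|\iota_Y\ell_I|^2=c_I|Y|^2$ for decomposable $(i-1)$-vectors $Y$, where norms are complex bilinear. This is trivial for $i=1$.

Suppose all constants vanish at level $i-1$. If $y\neq0$ lies in the radical of the plane $Y$, then $|\iota_Y\ell_I|^2$ can be computed on $y^\perp/y$, so it is zero. Thus this quadric vanishes on the reduced irreducible divisor $|Y|^2=0$. This proves the identity at level $i$.

Suppose $c_I\ne0$. For $i=1$ the form $\ell_I$ is a non-isotropic vector, and for $i=2$ it is a multiple of a complex structure. Both are conjugate to multiples of real forms. For $i\ge3$ it defines an $(i-1)$-fold vector cross product in dimension at least $2i+4$, and none exists by Brown and Gray [BG].

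So the constants vanish at every level, except possibly when $i=k=2$. At level $k$ the constant is nonzero because $\ell$ is real. The claim follows.

(b) Run the same induction for $\langle\iota_Y\psi_I,\iota_{Y'}\bar\psi_I\rangle=c_I\langle Y,Y'\rangle$, using the divisor $\langle Y,Y'\rangle=0$. For $i\le2$, a nonzero $c_I$ again gives a product conjugate to a real section.

For $i\ge3$ and $c_I\neq0$, contract with $i-3$ vectors. This gives a 3-form on some $\mathbb C^q$, $q>3$, whose contraction with each $x\ne0$ is nondegenerate on $\mathbb C^q/x$. The quotient bundle $Q$ on $\mathbb P^{q-1}$ then satisfies $Q\cong Q^*(1)$. Comparing first Chern classes gives $q=3$, a contradiction. ∎

### 7.1. $SU(n)/SO(n)$ and $\mathrm{Gr}_j(\mathbb C^n)$, $2\le j\le n/2$

The case $(n,e)=(4,2)$ is covered by Proposition 6.1, so we exclude it. Theorem 4.1(1) forces $e$ to be even or equal to $n-1$ for $SU(n)/SO(n)$, and it forces $k\le j$ for the Grassmannian. The case $k=j$ is treated in Section 8.

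For $n=3$, Corollary 5.5(a) and $(*)$ show that $U(2)$ fixes $F$.

In all other cases $n\ge2k+2$, by (4.3) or because $k<j$. Corollary 5.5(b) gives $F=(\psi\bar\psi)^d$ for a $k$-form $\psi$. If $k=1$, then $U(n-1)$ fixes $F$.

If $k\ge2$, apply Proposition 5.4 to $J=\{k-i+1,\dots,n-k+i-1\}$. This gives the hypothesis of Lemma 7.1(b). So $k=2$ and $Sp(n/2)$ fixes $F$, which settles $j=3$.

The remaining spaces do not occur with $k=2$. Take $J=\{1,2,3\}$ for $SU(n)/SO(n)$, and $J=\{1,2,3,n-3,n-2,n-1\}$ for $j\ge4$. A generic $J$-part is a power of a non-isotropic vector of $\mathbb C^6$, or of a product of two such vectors. This contradicts Proposition 5.4.

### 7.2. $\mathrm{Gr}_j(\mathbb R^n)$, $2\le j\le n/2$

The cases $n=5,7$ are covered by Propositions 4.2 and 6.1, and $n=6$ is the case $G=SU(4)$. Let $n\ge8$.

Suppose $n=8$ and $h=\omega_1+\omega_3+\omega_4$. Theorem 4.1(1) forces $j=4$. Corollary 5.5(b) gives $F=(\ell_1\ell_3\ell_4)^d$, with real vectors $\ell_i$ in the three 8-dimensional representations. For $J=\{1,2,3\}$, the $J$-parts of $\ell_1$ and $\ell_3$ lie in dual 4-dimensional modules. Their pairing is the value of the nonzero Clifford product $\ell_1\cdot\ell_3$ on a highest weight vector, so it is generically nonzero. This contradicts Proposition 5.4.

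In the other cases not covered by Proposition 6.1, we have $e\ge5$ and $n\ge2k+4$ by (4.3), and $2\le k\le j$ by Theorem 4.1(1). The case $k=j$ is treated in Section 8.

If $k<j$, then $F=\ell^d$ by Corollary 5.5(a). Apply Proposition 5.4 to the sets of nodes greater than $k-i$. Lemma 7.1(a) shows that $k=2$ and that $U(n/2)$ fixes $F$. This settles $j=3$.

For $j\ge4$, the faces defined by isotropic 4-spaces are admissible. The form $\ell$ is nondegenerate on some isotropic 4-space, which contradicts Proposition 5.4.

### 7.3. $Sp(n)/U(n)$ and $\mathrm{Gr}_j(\mathbb H^n)$, $n\ge3$

For $n=3$, the case $e=5$ is covered by Proposition 6.1. For $e=3$, the element $z$ has Jordan type $(3,2,2)$ and $h=\omega_1+\omega_3$. Corollary 5.5(b) would then give a real linear form on $\mathbb C^6=\mathbb H^3$, which does not exist.

Let $n\ge4$. Then $k$ is even and $\mu=d\omega_k$, with $d\in\{1,2\}$ by Theorem 4.1(3). By (4.3), the number $q=2n-2k$ satisfies
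$$q\ge4,\qquad q>(k+1)/2.\tag{7.1}$$
For the Grassmannian, Theorem 4.1(1) gives $k\le2j$. The case $k=2j$ is treated in Section 8, so assume $k<2j$.

The set $J=\{k-1,k,k+1\}$ is admissible. Its faces are the varieties $\mathrm{Gr}_2(I'/I)$, for isotropic flags $I\subset I'$ of dimensions $k-2$ and $k+2$.

*Claim 1: $F=\ell^d$ for a real primitive $k$-form $\ell$.*

For $Sp(n)/U(n)$ this is Corollary 5.5(a). For the Grassmannian we may assume $d=2$, and $N_J=S^5$. By Lemma 5.1, each $J$-part is a nondegenerate quadric in a totally isotropic subspace $W\subset\Lambda^2(I'/I)^*$. If $\dim W\le1$ always, Lemma 5.2(a) proves the claim.

Otherwise the generic $W$ canonically determines a line in $(I'/I)^*$ or in $I'/I$, namely the common factor or the common kernel of its forms. These lines form a line bundle on the variety of flags $I\subset I'$, outside a set of codimension two. Since $F$ is real, the quaternionic structure acts antilinearly on this bundle, with square $-1$.

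But the Picard group is generated by $\det I$ and $\det I'$, on which the quaternionic structure acts with square $+1$. Two antilinear lifts to the same line bundle differ by a constant, so their squares have the same sign. This contradiction proves Claim 1.

Let $\omega$ be the symplectic form. For isotropic $I$ of dimension $k-2$, let $\theta=\ell_I$ be the induced primitive 2-form on $I^\perp/I$. This space has dimension $q+4\ge8$.

*Claim 2: $\theta-c\omega$ is decomposable for some $c$.*

By Proposition 5.4, $\theta\wedge\theta$ vanishes on isotropic 4-spaces, so it is divisible by $\omega$. We may assume $\theta\ne0$. Choose an isotropic plane $P$ on which $\theta\ne0$.

On the $\theta$-orthogonal complement of $P$ in $P^\perp$, the form $\theta$ vanishes on isotropic planes, so it equals $c\omega$ there. Thus $\theta'=\theta-c\omega$ has rank two on $P^\perp$ and rank at most six in all. Only finitely many $c$ make $\theta-c\omega$ degenerate, so $c$ does not depend on $P$.

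Write $\theta'\wedge\theta'=\omega\wedge\eta$. Its vanishing on each $P^\perp$ gives $\eta|_P=0$, so $\eta$ is a multiple of $\omega$. Since $\theta'$ has a kernel, $\eta=0$. This proves Claim 2.

If $c\ne0$, primitivity shows that the decomposable form belongs to a symplectic plane. So $\theta$ is conjugate to a multiple of a real form. If $c=0$, then $\theta$ is zero or a highest weight vector.

For $k=2$ the form $\theta=\ell$ is real. So $c\ne0$, the plane is a quaternionic line, and $Sp(1)Sp(n-1)$ fixes $F$.

For $k\ge4$ the set $\{k-1,\dots,n\}$ is admissible, so $c=0$ for every $I$. Let the isotropic $k$-plane $v$ maximize $|\ell|$. For $I\subset v$, the highest weight form $\ell_I$ is maximal at $v$, so it is a multiple of the Hermitian product with $x_v$.

Hence the form $B$ of Proposition 3.4 vanishes on $\mathrm{Hom}(v/I,v^\perp/v)$. Any two maps of rank one lie in such a subspace, so $B$ vanishes on $\mathrm{Hom}(v,v^\perp/v)$. This space has dimension $kq$, while $\dim_{\mathbb C} X=kq+k(k+1)/2$. By (7.1) this contradicts Proposition 3.4.

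### 7.4. $E_6/Sp(4)$ and $E_6/SU(6)SU(2)$

By Propositions 4.2 and 6.2, $\mu=d(\omega_1+\omega_6)$. By Corollary 5.5(b), $F=(\psi\bar\psi)^d$ with $\psi$ a linear form on $\mathbb C^{27}$.

For the admissible set $J=\{1,3,4,5,6\}$, the $J$-parts of $\psi$ and $\bar\psi$ lie in dual 6-dimensional modules. Their pairing is the value of $\psi\otimes\bar\psi$ on a highest weight vector of weight $\omega_1+\omega_6-\sum_{i\in J}\alpha_i=\omega_2$. By Proposition 5.4 it always vanishes. So the adjoint component of $\psi\otimes\bar\psi$, which is the moment map of $\psi$, is zero.

By the Kempf–Ness theorem, $\psi$ is $E_6$-conjugate to a multiple of the trace form, so $F_4$ fixes $F$. This settles $E_6/SU(6)SU(2)$.

For $E_6/Sp(4)$ the set $\{1,\dots,5\}$ is also admissible. Its generic part is a power of a non-isotropic vector of $\mathbb C^{10}$. By Proposition 5.4, this space has no isoparametric family.

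## 8. Grassmannians with normal vectors of full rank

Let $N=\mathrm{Gr}_j(\mathbb K^n)$, with $k=j$ for $\mathbb K=\mathbb R,\mathbb C$ and $k=2j$ for $\mathbb K=\mathbb H$. Every normal vector at $W\in N$ is a multiple of an isometric embedding $W\to W^\perp$.

For a $(j-1)$-plane $U$, define $f_U(y)=f(U\oplus y\mathbb K)$ on the unit sphere of $U^\perp$. This variation captures the fraction $1/j$ of $|\nabla f|^2$. So $|\nabla f_U|^2=g^2(1-f_U^2)$, with $g$ independent of $U$.

On $M_\pm$ the Hessian of $f$ is a multiple of the projection to the normal space. Restriction of normal vectors to a line in $W$ is injective, so the Hessian of $f_U$ has rank $m_\pm+1\ge2$ there. Hence $f_U$ is the Cartan–Münzner polynomial of an isoparametric family of the sphere, with $g$ principal curvatures and multiplicities $m_\pm$.

### 8.1. The real case

The sphere has even dimension $e+1\ge6$, so $g\le2$ by the theorems of Cartan and Münzner.

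If $g=1$, then $f$ is a $j$-form that defines a vector cross product. By [BG], and since $n\ge2j+4$, we get $j=2$ and $f=\langle Jx,y\rangle$. This family is homogeneous.

If $g=2$, the eigenspaces of $f_U$ split the bundle $U^\perp$, over the unoriented Grassmannian, into two summands of rank at least two.

For $j=2$, the function $|x\wedge y|^2f$ is biquadratic and depends only on $x\wedge y$. So $f$ is the sectional curvature of a tensor as in Theorem C. The splitting of $TS^{n-1}$ forces $4\mid n$ [St, §27]. Conversely, normalize such a tensor to have eigenvalues $0$ and $1$. Differentiating in $x$ and $y$ separately shows that its sectional curvature satisfies (2.1).

Now let $j\ge3$. Write $n-j+1=e+2=2s+1$, and fix a $(j-3)$-plane inside $U$. We obtain a splitting of the orthogonal complement bundle over the unoriented Grassmannian of 2-planes in $\mathbb R^{2s+3}$. Let $E$ be the summand of smaller rank $a\ge2$.

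Through degree $2s+1$, the mod 2 cohomology is the ring of symmetric polynomials in $x,y$. The complement bundle has total Stiefel–Whitney class $h_{2s+1}(x,y,1)$, where $h_i$ is the complete symmetric polynomial. So $w(E)$ divides this polynomial, and $w_a(E)$ divides $h_{2s+1}(x,y)$.

Wu's formula $Sq\,w_a(E)=w_a(E)w(E)$ holds in the polynomial ring. So the lines on which $w_a(E)$ vanishes are stable under $(x,y)\mapsto(x+x^2,y+y^2)$, and hence are defined over $\mathbb F_2$. Neither $x$ nor $y$ divides $h_{2s+1}(x,y)$. Therefore $w_a(E)=(x+y)^a$ and $w(E)=(1+x+y)^a$.

Let $e_1,e_2,e_3$ be the elementary symmetric polynomials in three variables. We have shown that $e_1^2$ divides $h_{2s+1}(x,y,z)$. Put $\Gamma=\sum \gamma_it^i=(1+e_2t^2+e_3t^3)^{-1}$. Modulo $e_1^2$,
$$\textstyle\sum h_it^i\equiv(1+e_1t+e_2t^2+e_3t^3)\Gamma^2,\qquad\text{so}\qquad h_{2s+1}\equiv e_3\gamma_{s-1}^2+e_1\gamma_s^2 .$$
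Hence $\gamma_{s-1}=\gamma_s=0$. But $\gamma_{2i}\equiv e_2^i$ modulo $e_3$, a contradiction. So $j\ge3$ does not occur.

### 8.2. The complex and quaternionic cases

Here $g$ is even. Fix a $(j-2)$-plane inside $U$ and put $q=n-j+2\ge4$. We obtain polynomials $f_x$ on the fibres of the bundle $E=x^\perp$ over $\mathbb KP^{q-1}$.

By the classification completed in [DK], $\mathbb KP^{q-2}$ has finitely many congruence classes of isoparametric families, and $g=6$ occurs only for $\mathbb K=\mathbb C$, $q=5$. So the $f_x$ lie in one orbit of $U(q-1)$, respectively $Sp(q-1)$. The structure group of $E$ reduces to the identity component $H$ of the stabilizer.

*We show that $g=2$.* Suppose $g>2$. Then $f_x$ is not invariant under any hyperplane reflection. Otherwise, being even, it would be invariant under the geodesic symmetry of the sphere at some point. That point would lie on a focal submanifold whose second fundamental form vanishes there, which is impossible for $g>2$.

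The ring $H^*(BH;\mathbb C)$ is polynomial. So the characteristic homomorphism to $H^*(\mathbb KP^{q-1};\mathbb C)=\mathbb C[t]/(t^q)$ lifts to a graded homomorphism to $\mathbb C[t]$. Setting $t=1$ gives an element $s$ of a complexified Cartan subalgebra of $H$. It annihilates $f_x$, and its eigenvalues are determined by $c(E)=1+t+\dots+t^{q-1}$.

For $\mathbb K=\mathbb C$ the eigenvalues are, up to sign, the $q$-th roots of unity $\zeta\ne1$. In each monomial $\prod y_{\zeta_i}\prod\bar y_{\eta_i}$ of $f_x$ we have $\sum\zeta_i=\sum\eta_i$. For $g=4$, the two pairs coincide or both are antipodal. For $g=6$ and $q=5$, the two triples coincide. Some eigenvalue $\zeta$ has no antipode among the eigenvalues, so $y_\zeta$ enters only through $|y_\zeta|^2$. This gives a forbidden reflection.

For $\mathbb K=\mathbb H$ the eigenvalues are the $2q$-th roots of unity other than $\pm1$, and $g=4$. The same monomial argument shows that $H$ contains a maximal torus of $Sp(q-1)$. So $H$ is a product of unitary and symplectic groups. All invariants of odd degree vanish at $s$, so $-s$ is Weyl conjugate to $s$ in $H$. This excludes unitary factors. Thus $f_x$ depends only on the norms of the blocks, which again gives a forbidden reflection.

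*The case $g=2$.* Now $E$ splits into two proper $\mathbb K$-subbundles. By Glover, Homer and Stong [GHS], every proper nonzero complex subbundle of $T\mathbb CP^m$, or equivalently of $x^\perp$, has rank or corank one. Pulling back to $\mathbb CP^{2q-1}$ excludes $\mathbb K=\mathbb H$.

For $\mathbb K=\mathbb C$, one of the functions $p=\frac12|x\wedge y|^2(1\pm f)$ is a Hermitian form in $y$ of rank one and trace $|x|^2$, which annihilates $x$. By symmetry, $p$ is multilinear in $x,\bar x,y,\bar y$.

Factor this polynomial matrix of rank one as a column times a row. Neither factor is constant, since the image is orthogonal to $x$. So $p=|\psi(x,y)|^2$, with $\psi$ bilinear or sesquilinear. Since $\psi(x,x)=0$, the form $\psi$ is bilinear and skew. The trace condition makes it unitary.

For $j=2$ the family is therefore homogeneous under $Sp(n/2)$.

For $j\ge3$, fix only a $(j-3)$-plane. Each fibre of $E=x^\perp$ over $\mathbb CP^{q}$ then carries a symplectic form, determined up to phase. So $E\cong E^*\otimes L$ for a line bundle $L$, and $2c_1(E)=q\,c_1(L)$. This is impossible, since $c_1(E)$ is a generator and $q>2$.

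## 9. The space $E_6/Spin(10)U(1)$

This is a Hermitian symmetric space $N$ of complex dimension 16. In this section $M_\pm$ denote the singular leaves in $N$.

Scale the metric so that the restricted roots are $\varepsilon_i$, $2\varepsilon_i$ and $\varepsilon_1\pm\varepsilon_2$, of multiplicities $8$, $1$ and $6$, with $|\varepsilon_i|=1$. Projective lines in $N$ then have area $\pi$. We have $\mu=d(2\varepsilon_1+2\varepsilon_2)$, $\lambda^2=8d^2$ and $m_++m_-=16/d$, with $d\in\{1,2\}$.

Since $\chi(M_+)+\chi(M_-)=\chi(N)=27$, one multiplicity is odd, and hence both are. By Theorem 4.1(3) there are two cases:

- $d=1$, and both normal bundles are orientable;
- $d=2$ and, after relabelling, $(m_+,m_-)=(1,7)$ with $w_-$ nontrivial.

In both cases the numbers $\bar m_\pm$ are odd and add up to 16.

**Step 1: one singular leaf has codimension two.** A class in $\pi_{17}(G)$ detected by $\sigma$ acts on $H^*(\Pi_\pm;\mathbb Q)$ by a locally nilpotent derivation $\partial$. We have $\partial u=1$ for some $u$ of degree 16. So the ring is $\ker\partial\otimes\mathbb Q[u]$. By (4.2) it equals $\Lambda(a)\otimes\mathbb Q[u]$, with $\deg a=\bar m_\mp$.

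By [TW], the minimal model of $N$ has generators $t,w,x,x'$ of degrees $2,8,17,23$, and its differential satisfies $\mathrm dx=t(t^8-3w^2)$. The homotopy fibre of $M_\pm\to N$ is $\Pi_\pm$. So a model of $M_\pm$ is obtained by adjoining $a$ and $u$, with
$$\mathrm da=\beta,\qquad \mathrm du=\kappa x+a\gamma,\qquad\beta,\gamma\in\mathbb Q[t,w],\quad\kappa\in\mathbb Q.$$
Here $\kappa\ne0$, because $\partial$ is the Wang derivation of the pull-back to $S^{17}$.

The equation $\mathrm d^2u=0$ shows that $\beta$ divides $t(t^8-3w^2)$. The second factor is irreducible over $\mathbb Q$, so $\{\bar m_+,\bar m_-\}=\{1,15\}$. We may thus assume that $m_+=1$, that $m_-+1=16/d$, and that $t$ vanishes rationally on $M_-$.

It follows that $M_+$, suitably oriented, is Poincaré dual to $\delta t$ with $\delta\ge1$. Here $t$ is the positive generator of $H^2(N;\mathbb Z)$. If $d=2$, then $H_1(N\setminus M_+)=\mathbb Z/\delta$ carries the nontrivial character $w_-$, so $\delta$ is even. In both cases $\delta\ge d$.

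**Step 2: $M_+$ is complex.** The density found in Lemma 3.1 gives
$$\frac{\operatorname{vol}N}{\operatorname{vol}M_+}=2\pi\int_0^{\pi/\lambda}\frac2\lambda\sin\frac{\lambda r}2\cos^{m_-}\frac{\lambda r}2\,\mathrm dr=\frac{8\pi}{\lambda^2(m_-+1)}=\frac{\pi}{16d}.$$
The Kähler form $\omega$ has class $\pi t$. Wirtinger's inequality gives
$$\operatorname{vol}M_+\ge\int_{M_+}\frac{\omega^{15}}{15!}=\frac{16\delta}\pi\operatorname{vol}N .$$
So $\delta=d$, equality holds, and $M_+$ is a complex hypersurface of degree $d$.

**Step 3: $d=1$.** Let $\xi$ be a unit normal vector of $M_+$. All unit normal vectors belong to one holonomy orbit. The normal space of this orbit at $\xi$ is the 8-dimensional kernel of the Jacobi operator.

Hence the shape operator $S_\xi$ vanishes on the 7-dimensional orthogonal complement $E$ of $\xi$ in this kernel. Since $M_+$ is complex, $S_\xi$ also vanishes on $iE$. The Jacobi operator has eigenvalue $2$ on $iE$. So there is a focal point of multiplicity at least 7 at distance $\pi/(2\sqrt2)=d\pi/\lambda$. For $d=2$ that focal point has multiplicity $m_+=1$. Therefore $d=1$.

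**Step 4: homogeneity.** Now $M_+=\{\psi=0\}$ is a hyperplane section of $N\subset\mathbb CP^{26}$. Away from $M_+$, both $\log|\psi|^2$ and $\log(1-f)$ have constant Laplacian, the latter by the density formula. Their difference is bounded, so it extends across $M_+$ and is constant.

Thus $|\psi|^2$ is a multiple of $1-f$ and has no component in the adjoint representation. So the moment map of $\psi$ vanishes. As in §7.4, $F_4$ fixes $\psi$. It acts on $N$ with cohomogeneity one, so the family is homogeneous.

## 10. Conclusion

Section 2 proves the existence part of Theorem A. For the converse, Propositions 4.2, 6.1 and 6.2 treat the quotients of $G_2$, $F_4$, $E_7$ and $E_8$. The quotients of $E_6$ other than $E_6/F_4$ are treated in §7.4 and Section 9. The classical spaces outside the series $SO(2m)/U(m)$ and $SU(2m)/Sp(m)$ are treated in §§7.1–7.3 and Section 8. Among these, inhomogeneous families can occur only on $\mathrm{Gr}_2(\mathbb R^{4m})$.

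Theorem B follows from Propositions 4.2, 6.1 and 6.2 and from §7.4. Theorem C follows from Proposition 6.1, §7.2 and §8.1, together with §7.1 for $n=6$. The family of $\langle Jx,y\rangle$ corresponds to the tensor with sectional curvature $\langle Jx,y\rangle^2$. ∎
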